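\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage{parskip}

\titleformat*{\section}{\scshape\filcenter}
\titlelabel{\thetitle.\hspace{.25cm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\Cone}{\overline{\mathcal{C}}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{\Large\textbf{DEGREE OF IRRATIONALITY OF HYPER-K\"AHLER MANIFOLDS OF KUMMER TYPE}}
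\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The \textit{degree of irrationality} $\irr(X)$ of a complex projective variety $X$ is the least degree of a dominant rational map $X \dashrightarrow \P^{\dim X}$. It equals $1$ exactly when $X$ is rational, and for a curve it is the gonality. A sufficiently positive canonical bundle forces $\irr(X)$ to be large. When $K_X$ is trivial, the basic question is whether a primitive polarization of large degree has the same effect on a very general member of the family. This was conjectured for K3 surfaces in \cite{BDELU17}, whereas Chen \cite{Chen19} showed that abelian surfaces of Picard number one all have $\irr \leq 4$. In this paper we consider the question for hyper-K\"ahler manifolds of higher dimension, and settle it for one of the known deformation types: sixfolds of generalized Kummer type have bounded degree of irrationality.

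Recall that a hyper-K\"ahler manifold $X$ is of \textit{$\Kum^n$-type} if it is a deformation of the $2n$-dimensional generalized Kummer variety of an abelian surface. Write $q$ for the Beauville--Bogomolov form. For each $n \geq 2$ and $d \geq 1$ there is a four-dimensional family of such manifolds carrying a primitive polarization $L$ with $q(L) = 2d$, and its very general member has $\Pic(X) = \Z L$. When $n = 3$ one has $L^6 = 480d^3$, so these varieties do not form a bounded family as $d$ varies. Nevertheless:

\begin{thm}\label{thm:six}
Every projective hyper-K\"ahler sixfold $X$ of $\Kum^3$-type satisfies
\[ \irr(X) \leq 192. \]
\end{thm}

In dimension four we obtain a bound which depends on the arithmetic of $d$. Let $m(d)$ be the least positive value of $3da^2 - b^2$ with $a, b \in \Z$.

\begin{thm}\label{thm:four}
There is an absolute constant $C$ such that every hyper-K\"ahler fourfold $X$ of $\Kum^2$-type with an ample line bundle $L$ of square $q(L) = 2d$ satisfies
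\[ \irr(X) \leq C \cdot m(d)^2. \]
In particular $\irr(X) \leq 12Cd$ for all $d$, and $\irr(X) \leq 9C$ whenever $d = 3k^2+1$ or $d$ is a prime congruent to $7$ modulo $12$.
\end{thm}

To our knowledge, these are the first infinite series of locally complete families of primitively polarized hyper-K\"ahler manifolds for which the degree of irrationality is known to stay bounded. The estimates that come from projecting a projective model all grow with $d$. We do not claim that $192$ is optimal, nor that a uniform bound holds for all fourfolds of $\Kum^2$-type.

In the other direction, a theorem of Alzati and Pirola \cite{AP92} gives $\irr(X) \geq n+1$ for any projective hyper-K\"ahler manifold of dimension $2n$. Voisin \cite{Voisin22} studied several measures of irrationality for these varieties, and raised the possibility of better lower bounds depending on numerical data, like those of Martin \cite{Martin22} for abelian surfaces. By Theorem~\ref{thm:six}, no such bound can tend to infinity with the polarization in $\Kum^3$-type. The closest earlier upper bound is an observation of Gounelas and Ottem (see \cite[\S 1.2]{CM26}): for infinitely many degrees, the Hilbert square of a very general K3 surface is the Fano variety of a cubic fourfold, and so has bounded degree of irrationality. Those examples have Picard number two and lie in a single bounded family. For Kummer type, a projective description of one locally complete family of fourfolds was found only recently, by Giovenzana, Rojas and Song \cite{GRS26}.

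The proof of Theorem~\ref{thm:six} takes place on a sixfold $Y$ of K3$^{[3]}$-type, constructed by Floccari \cite{Floccari24} as a resolution of the quotient of $X$ by a group $G \cong (\Z/2)^5$. We cancel the degree of the polarization by imposing multiplicities, given by a sum of squares, along fixed loci of involutions; this technique is due to Chen \cite{Chen19} in the case of abelian surfaces. Using eight of the sixteen exceptional divisors of $Y$, we produce an isotropic class, and from it a Lagrangian fibration. The delicate point is to remove the fixed divisors of this class in such a way that the other eight exceptional divisors become vertical. Once this is done, the quotient of $X$ by a subgroup of order $16$ is birationally fibered over $\P^3$ in abelian threefolds of type $(1,1,2)$, and a relative Gauss map shows that it has degree of irrationality at most $12$. Fourfolds are treated in \S\ref{sec:four}.

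\section{Set-up}\label{sec:setup}

Let $X$ be a projective hyper-K\"ahler sixfold of $\Kum^3$-type. We will use the following construction. Parts (a) and (b) are due to Floccari \cite[Theorem 1.1 and \S 2]{Floccari24}, and for (c) see Floccari--Fu \cite[\S 1.2]{FF26}.

\begin{thm}\label{thm:floccari}
There are groups $G_1 \subset G$ of automorphisms of $X$, with $G \cong (\Z/2)^5$ and $G_1$ of index two, having the following properties. Put $T = G \setminus G_1$.
\begin{enumerate}
\item[(a)] The fixed locus of each $\tau \in T$ has a unique four-dimensional component $W_\tau$, and the sixteen $W_\tau$ are distinct. All other components of fixed loci of nontrivial elements of $G$ have dimension at most two.
\item[(b)] The blow-up $Y \to X/G$ of the reduced singular locus is a projective hyper-K\"ahler manifold of K3$^{[3]}$-type. It has sixteen exceptional prime divisors $E_\tau$, where $E_\tau$ maps onto the image of $W_\tau$.
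\item[(c)] The classes $e_\tau = [E_\tau]$ are pairwise orthogonal and $q(e_\tau) = -2$.
\end{enumerate}
\end{thm}

Here and until the end of \S\ref{sec:bounds}, $q$ denotes the form of $Y$. It has signature $(1, \rho(Y)-1)$ on $\Pic(Y)$ and satisfies the Fujiki relation $x^6 = 15\,q(x)^3$. Fix an ample class $\alpha \in \Pic(Y)$, and let
\[ \Cone = \{ x \in \Pic(Y)_\R \mid q(x) \geq 0,\ q(x,\alpha) \geq 0 \} \]
be the closed positive cone. Any two elements of $\Cone$ pair nonnegatively, as do any two distinct prime divisors. A nonzero class which is effective or lies in $\Cone$ pairs positively with $\alpha$. We also need three deeper facts, valid on every projective manifold of K3$^{[3]}$-type.

\begin{enumerate}
\item[(F1)] Let $R$ be a prime divisor with $q(R) < 0$, and let $r$ be the primitive class on the ray spanned by $[R]$. Then either $q(r) = -2$, or $q(r) = -4$ and $q(r,x)$ is even for all $x \in H^2(Y,\Z)$ \cite[Theorem 1.2]{Markman13}.
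\item[(F2)] If $x \in \Pic(Y)$ and $q(x) = -2$, then $x$ or $-x$ is effective \cite[Theorem 1.11]{Markman13}.
\item[(F3)] Let $f \in \Pic(Y) \cap \Cone$ be primitive, with $q(f) = 0$ and $q(f,R) \geq 0$ for every prime divisor $R$. Then some projective hyper-K\"ahler manifold $Y'$ birational to $Y$ has a Lagrangian fibration $\pi \colon Y' \to \P^3$ with $\pi^*\O(1) = f$ (\cite[Proposition 4.2]{Huybrechts03} and \cite[Corollary 1.1]{Matsushita17}; see also \cite{Markman14}). The fibers of $\pi$ are connected of pure dimension three \cite{Matsushita00}, and the smooth ones are abelian threefolds.
\end{enumerate}

Fix a character $\chi \colon G \to \{\pm 1\}$ which is nontrivial on $G_1$. Its kernel $H$ has order $16$, and it divides $T$ into two sets of eight elements:
\[ I = \{ \tau \in T \mid \chi(\tau) = -1 \} \quad \text{and} \quad J = \{ \tau \in T \mid \chi(\tau) = 1 \}. \]

\begin{lem}\label{lem:cover}
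One has $\C(X/H) = \C(Y)(\sqrt{g})$ for a rational function $g$ on $Y$ which has odd order along the $E_\tau$ with $\tau \in I$, and even order along all other prime divisors. Both $\sum_{\tau \in I} e_\tau$ and $\sum_{\tau \in J} e_\tau$ are divisible by two in $\Pic(Y)$.
\end{lem}

\begin{proof}
Take a nonzero $u \in \C(X)$ on which $G$ acts through $\chi$, and put $g = u^2$. Since $X \to X/G$ is \'etale in codimension one, $g$ has even order along every prime divisor of $Y$ other than the sixteen $E_\tau$.

A general point of $W_\tau$ has stabilizer $\langle \tau \rangle$, and $\tau$ acts by $-1$ on the normal space. Over a neighborhood of its image, $Y$ is therefore the quotient of $\Bl_{W_\tau} X$ by $G$, and the quotient map has ramification index two along the exceptional divisor $\widetilde{E}$. Thus $\ord_{E_\tau}(g) = \ord_{\widetilde{E}}(u)$. As $\tau$ fixes $\widetilde{E}$ pointwise and acts by $-1$ on its normal bundle, this order is odd exactly when $\chi(\tau) = -1$.

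The divisor of $g$ now shows that $\sum_I e_\tau$ is divisible by two. For $\sum_J e_\tau$, multiply $\chi$ by the character with kernel $G_1$, which interchanges $I$ and $J$.
\end{proof}

Consider the lattice
\[ N = \{ x \in \Pic(Y) \mid q(x, e_\tau) = 0 \text{ for all } \tau \in I \}. \]
Let us call $(f,s) \in N \times N$ a \textit{good pair} if
\[ f \in \Cone, \qquad q(f) = 0, \qquad q(f,s) = 1. \]

\begin{prop}\label{prop:exist}
Good pairs exist.
\end{prop}

\begin{proof}
Let $h$ be twice the pullback to $Y$ of an ample line bundle on $X/G$. Then $h$ is nef and big, and $q(h)$ is a positive multiple of $4$. Since $E_\tau$ maps to a fourfold, $h^5 \cdot e_\tau = 0$, so $q(h, e_\tau) = 0$ for all $\tau \in T$.

The positive integer $2q(h) - 5$ is congruent to $3$ modulo $8$. By the three-squares theorem it is a sum of three squares, which are necessarily odd. Hence there are odd integers $c_\tau$, indexed by $\tau \in J$ and five of them equal to $1$, such that
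\[ \sum_{\tau \in J} c_\tau^2 = 2q(h). \]
Put
\[ f = h - \frac{1}{2} \sum_{\tau \in J} c_\tau e_\tau. \]
This class is integral by Lemma~\ref{lem:cover}, and it lies in $N$. We have $q(f) = q(h) - \frac12 \sum c_\tau^2 = 0$ and $q(f,h) > 0$, so $f \in \Cone$. Finally $q(f, e_\tau) = c_\tau$ for $\tau \in J$, so we may take $s = e_\tau$ for any $\tau \in J$ with $c_\tau = 1$.
\end{proof}

We will also need a degree estimate for abelian threefolds over the field $K = \C(\P^3)$, which does not require a rational point.\footnote{The algebraic closure $\overline{K}$ is isomorphic to $\C$ as an abstract field, so the theory of complex abelian varieties applies over it.}

\begin{lem}\label{lem:gauss}
Let $P$ be a smooth projective variety over $K$ which becomes an abelian threefold over $\overline{K}$, and let $M$ be an ample line bundle on $P$ with $M^3 = 12$. Suppose that every divisor on $P$ is numerically a rational multiple of $M$. Then there is a dominant rational map $P \dashrightarrow \P^1_K \times \P^2_K$ of degree at most $12$.
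\end{lem}

\begin{proof}
By Riemann--Roch, $h^0(M) = 2$. The movable part of $|M|$ is defined over $K$, so it is numerically $\lambda M$ with $\lambda > 0$. It then has $2\lambda^3$ independent sections, which forces $\lambda = 1$. Thus $|M|$ has no fixed component, and a general member $D$ over $\overline{K}$ is reduced. If $D$ were reducible, then by Bertini's theorem it would be a sum of $k \geq 2$ algebraically equivalent divisors, and $k^3$ would divide $12$. So $D$ is integral.

Choose bases $s_0, s_1$ of $H^0(P,M)$ and $\eta_1, \eta_2, \eta_3$ of $H^0(P, \Omega^1_{P/K})$ over $K$. The $\eta_i$ trivialize $\Omega^1_{P/K}$. Put $t = s_1/s_0$, write $dt = \sum u_i \eta_i$ with $u_i \in K(P)$, and define
\[ \varphi = \big( t, [u_1 : u_2 : u_3] \big) \colon P \dashrightarrow \P^1_K \times \P^2_K. \]
On a general fiber $D = \{ s_1 = c s_0 \}$ of $t$, the second component of $\varphi$ is the Gauss map of $D$. This map is dominant because $D$ is integral and ample \cite[Proposition 4.4.2]{BL04}. It is given by three sections of $M|_D$, namely the derivatives of $s_1 - cs_0$ along the vector fields dual to the $\eta_i$. Hence $\varphi$ is dominant and $\deg \varphi \leq (M|_D)^2 = 12$.
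\end{proof}

\section{Degree bounds}\label{sec:bounds}

The class $f$ of Proposition~\ref{prop:exist} may pair negatively with some prime divisor, in which case (F3) does not apply to it. The usual remedy is to reflect $f$ in that divisor, but the result need not lie in $N$. We reflect instead in the orthogonal projection of the divisor to $N_\Q$. The divisibility of $\sum_I e_\tau$ is what makes this reflection integral.

\begin{prop}\label{prop:reflect}
There is a good pair $(f,s)$ such that $q(f,R) \geq 0$ for every prime divisor $R \subset Y$.
\end{prop}

\begin{proof}
Choose a good pair for which the positive integer $q(f,\alpha)$ is minimal, and suppose that $q(f,R) < 0$. Then $[R] \notin \Cone$, so $q(R) < 0$. Let $r$ be the primitive class on the ray of $[R]$. Since $f \in N$, the divisor $R$ is not one of the $E_\tau$ with $\tau \in I$. Therefore
\[ n_\tau := q(r, e_\tau) \geq 0 \quad \text{for } \tau \in I, \]
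and $\sum_I n_\tau$ is even by Lemma~\ref{lem:cover}. The orthogonal projection of $r$ to $N_\Q$ is
\[ r' = r + \frac12 \sum_{\tau \in I} n_\tau e_\tau. \]
It satisfies $q(r', \alpha) > 0$, and $q(x, r') = q(x, r)$ for all $x \in N$. In particular $q(f, r') < 0$, so $r' \notin \Cone$ and
\[ q(r') = q(r) + \frac12 \sum_{\tau \in I} n_\tau^2 < 0. \]
Consider the reflection $w(x) = x - 2\frac{q(x,r')}{q(r')} r'$ of $\Pic(Y)_\R$. It preserves $\Cone$, and we claim that it preserves $N$.

We apply (F1). If $q(r) = -2$, then $\sum n_\tau^2 < 4$ and $\sum n_\tau$ is even. So either all $n_\tau$ vanish, or two of them equal $1$ and the rest vanish. If $q(r) = -4$, then $\sum n_\tau^2 < 8$ and each $n_\tau$ is even. So either all $n_\tau$ vanish, or one of them equals $2$ and the rest vanish. This leaves four cases, in which $e, e'$ denote distinct classes among the $e_\tau$ with $\tau \in I$:
\[
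\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
q(r) & r' & q(r') & w(x) - x \ \text{ for } x \in N \\ \hline
-2 & r & -2 & q(x,r)\, r \\
-2 & r + \frac12 (e + e') & -1 & q(x,r)\,(2r + e + e') \\
-4 & r & -4 & \frac12\, q(x,r)\, r \\
-4 & r + e & -2 & q(x,r)\,(r + e)
\end{array}
\]
Every entry of the last column is integral, because $q(x,r)$ is even when $q(r) = -4$. This proves the claim.

It follows that $(w(f), w(s))$ is a good pair. But
\[ q(w(f), \alpha) = q(f,\alpha) - 2\,\frac{q(f,r')}{q(r')}\, q(r',\alpha) < q(f,\alpha), \]
contradicting minimality.
\end{proof}

Fix a pair $(f,s)$ as in Proposition~\ref{prop:reflect}. The class $f$ is primitive since $q(f,s) = 1$, so (F3) applies. A birational map of hyper-K\"ahler manifolds is an isomorphism in codimension one and preserves $q$. We may therefore replace $Y$ by $Y'$, the $E_\tau$ by their strict transforms, and $\alpha$ by an ample class on $Y'$, without affecting Theorem~\ref{thm:floccari}(c) or Lemma~\ref{lem:cover}. We then have a Lagrangian fibration
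\[ \pi \colon Y \to \P^3 \quad \text{with} \quad \pi^* \O(1) = f. \]
Let $F$ be its generic fiber, a smooth projective threefold over $K = \C(\P^3)$.

\begin{lem}\label{lem:theta}
The line bundle $\theta = s|_F$ is ample with $\theta^3 = 6$, and every divisor on $F$ is numerically a multiple of $\theta$.
\end{lem}

\begin{proof}
Since $q(f) = 0$, the polarized Fujiki relation gives
\[ x|_F \cdot y|_F \cdot z|_F = f^3 \cdot x \cdot y \cdot z = 6\, q(f,x)\, q(f,y)\, q(f,z) \]
for all $x,y,z \in \Pic(Y)$. In particular $\theta^3 = 6$. For any $x$, the restriction $\delta$ of $x - q(f,x)s$ to $F$ satisfies $\delta \cdot \alpha^2 = \delta^2 \cdot \alpha = 0$, so it is numerically trivial by the Hodge index theorem. Thus $x|_F \equiv q(f,x)\theta$. Every divisor on $F$ extends to $Y$, and the case $x = \alpha$ shows that $\theta$ is ample.
\end{proof}

\begin{lem}\label{lem:vertical}
For each $\tau \in I$, the image $\pi(E_\tau)$ is a plane in $\P^3$.
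\end{lem}

\begin{proof}
We have $q(f - e_\tau) = -2$, so one of $\pm(f - e_\tau)$ is effective by (F2). The prime divisor $E_\tau$ has negative square and hence does not move, whereas $h^0(f) = 4$. So $e_\tau - f$ is not effective, and $f - e_\tau$ is. Every member of $|f|$ is the pullback of a plane, so $\pi(E_\tau)$ lies in a plane. It is the whole plane because the fibers of $\pi$ have dimension three.
\end{proof}

Let $\nu \colon P \to F$ be the normalization of $F$ in the quadratic extension $\C(X/H)$ of $\C(Y) = K(F)$. By Lemmas~\ref{lem:cover} and~\ref{lem:vertical}, $g$ has even order along every prime divisor of $F$. Hence $\nu$ is an \'etale double cover. We must check that it is not induced by a double cover of the base.

\begin{prop}\label{prop:connected}
The $K$-variety $P$ is geometrically connected.
\end{prop}

\begin{proof}
Otherwise $K' = H^0(P, \O_P)$ is a nontrivial field extension of $K$. The map $\nu$ factors through the integral variety $F_{K'}$, so $K'/K$ is quadratic and $P = F_{K'}$. After multiplying $g$ by a square in $\C(Y)$, we may then assume that $g = \pi^* g_0$ with $g_0 \in K$.

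Pick $\tau_0 \in I$ and let $\Pi = \pi(E_{\tau_0})$. Each component $R$ of $\pi^*\Pi$ dominates $\Pi$, since $\pi$ is equidimensional, and so
\[ \ord_R(g) = \ord_\Pi(g_0) \cdot \mult_R(\pi^*\Pi). \]
Taking $R = E_{\tau_0}$ shows that $\ord_\Pi(g_0)$ is odd. By Lemma~\ref{lem:cover}, every component of odd multiplicity in $\pi^*\Pi$ is then one of the $E_\tau$ with $\tau \in I$. As $\Pi$ is a plane, we obtain
\[ f = \sum_{\tau \in I'} e_\tau + 2x \]
for some $I' \subset I$ and $x \in \Pic(Y)$. Pairing with $s \in N$ gives $1 = 2q(x,s)$, which is absurd.
\end{proof}

Putting these statements together, we get:

\begin{thm}\label{thm:twelve}
The quotient $X/H$ satisfies $\irr(X/H) \leq 12$.
\end{thm}

\begin{proof}
Over $\overline{K}$, the variety $P$ is a connected \'etale double cover of an abelian threefold. It is therefore an abelian threefold, and the covering involution is a translation. By Lemma~\ref{lem:theta}, $M = \nu^*\theta$ is ample with $M^3 = 12$. Any divisor $D$ on $P$ satisfies $2D \equiv \nu^*\nu_* D$, so it is numerically a rational multiple of $M$. By Lemma~\ref{lem:gauss}, the field $\C(X/H) = K(P)$ has degree at most $12$ over the function field of $\P^1_K \times \P^2_K$. The latter is purely transcendental over $\C$.
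\end{proof}

\begin{cor}
There is a dominant rational map $X \dashrightarrow \P^6$ of degree at most $192$.
\end{cor}

\begin{proof}
Compose the quotient map $X \to X/H$, which has degree $16$, with the map given by Theorem~\ref{thm:twelve}.
\end{proof}

This completes the proof of Theorem~\ref{thm:six}.

\section{Fourfolds}\label{sec:four}

Now let $X$ be of $\Kum^2$-type, and let $L$ be ample with $q(L) = 2d$, so that $L^4 = 9q(L)^2 = 36d^2$. The involution of the generalized Kummer fourfold $K_2(A)$ induced by $-1_A$ deforms to an involution $\iota$ of $X$ acting trivially on $H^2(X,\Z)$ \cite[Theorem 2.1]{HT13}. Its fixed locus consists of a K3 surface $W$ and $36$ points, and
\[ V = (\Bl_W X)/\iota \]
is a projective primitive symplectic variety with $\Q$-factorial terminal singularities (see \cite{KM18}). Here there is only one exceptional divisor, so the sum of squares of \S\ref{sec:setup} is replaced by an equation of Pell type.

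Let $\sigma$ be the symplectic form, scaled so that $\int_V (\sigma\bar\sigma)^2 = 6$. On any projective primitive symplectic variety, the class of the symplectic form on a resolution is a pullback, and the Fujiki relation holds \cite{Schwald20}, \cite[\S 5]{BakkerLehn22}. In dimension four, polarizing this relation gives
\begin{equation}\label{eq:fujiki}
x^4 = Q(x)^2 \quad \text{for } x \in N^1(V)_\R, \qquad \text{where} \quad Q(x,y) = \int x\, y\, \sigma \bar\sigma
\end{equation}
and $Q(x) = Q(x,x)$. The form $Q$ on $N^1(V)_\R$ is a positive multiple of the Beauville--Bogomolov form. By the \textit{positive cone} we mean the component of $\{Q > 0\}$ containing the ample classes.

\begin{lem}\label{lem:class}
The positive cone of $V$ contains a Cartier divisor $D$ such that $D^4 = 32\, m(d)^2$ and $Q(D,R) \geq 0$ for every prime divisor $R \subset V$.
\end{lem}

\begin{proof}
We first compute $L^2 \cdot W$. The class of $W$ remains of type $(2,2)$ on all deformations of $X$, so the quadratic form $x \mapsto x^2 \cdot W$ is a constant multiple of $q$ \cite[\S 1.11]{Huybrechts99}. On $K_2(A)$, the surface $W$ is the closure of the set of triples $\{0, z, -z\}$. A class $\beta \in H^2(A)$ induces a class $x$ with $q(x) = \beta^2$, which pulls back to $2\beta$ under the degree two map $A \dashrightarrow W$. So the constant is $2$, and $L^2 \cdot W = 4d$.

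Let $E \subset \Bl_W X$ be the exceptional divisor. Its image $\bar{E} \subset V$ and the norm $\bar{L}$ of $L$ are Cartier, and they pull back to $2E$ and $2L$. Hence
\[ \bar{L}^4 = 8 \cdot 36d^2, \qquad \bar{L}^3 \cdot \bar{E} = 0, \qquad \bar{L}^2 \cdot \bar{E}^2 = -8 \cdot 4d. \]
Comparing with \eqref{eq:fujiki}, we find
\[ Q(a\bar{L} - b\bar{E}) = \sqrt{32}\,(3da^2 - b^2). \]
So there are Cartier divisors $D$ in the positive cone with $D^4 = 32\,m(d)^2$.

Among them choose one minimizing $Q(D,\alpha)$, where $\alpha$ is a fixed ample divisor on $V$. This is possible since these values lie in a discrete set. If $Q(D,R) < 0$ for a prime divisor $R$, then $Q(R) < 0$. On a projective $\Q$-factorial terminal primitive symplectic variety, the reflection in a prime divisor of negative square is an integral Hodge isometry of $H^2$ \cite[\S 3]{LMP24}. It takes $D$ to a Cartier class in the positive cone with the same square and smaller pairing with $\alpha$, which is a contradiction.
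\end{proof}

The next statement is standard for smooth hyper-K\"ahler manifolds. We include a proof for $V$.

\begin{lem}\label{lem:volume}
Every $\Q$-divisor $B$ in the positive cone of $V$ is big. If moreover $Q(B,R) \geq 0$ for all prime divisors $R$, then $\vol(B) = B^4$.
\end{lem}

\begin{proof}
Assume first that $B$ is big. By \cite[Theorem 1.2]{BCHM10}, applied to a small effective multiple of $B$, there is a $B$-negative birational contraction $V \dashrightarrow V'$ such that the pushforward $B'$ is nef and big. The variety $V'$ has trivial canonical class and canonical singularities, and it is again primitive symplectic, since $\sigma^2$ vanishes along no divisor of $V'$. On a common projective resolution $p \colon U \to V$, $p' \colon U \to V'$ we have
\[ p^*B = B_+ + B_-, \qquad B_+ = p'^*B', \]
with $B_-$ effective and $p'$-exceptional. Define $Q$ on $H^{1,1}(U,\R)$ by the integral in \eqref{eq:fujiki}. The Fujiki relation on $V'$ gives $\vol(B) = B_+^4 = Q(B_+)^2$, and $Q(B_+) > 0$ as $B_+$ is nef and big. The projection formula for $p'$ gives $Q(B_+, B_-) = 0$.

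Let $\omega$ be a K\"ahler class on $U$. If $x \in H^{1,1}(U,\R)$ and $Q(x,\omega) = 0$, then $x\sigma \in H^{3,1}(U)$ is primitive, because $H^{4,2}(U)$ is dual to $H^{0,2}(U) = \C\bar\sigma$. The Hodge--Riemann relations then give $Q(x) \leq 0$. So $Q$ has only one positive eigenvalue, and consequently $Q(B_-) \leq 0$. Hence
\[ 0 < Q(B) = Q(B_+) + Q(B_-) \leq Q(B_+), \]
and $\vol(B) \geq Q(B)^2$. By continuity of the volume, the big classes form a closed as well as open subset of the positive cone. This proves the first assertion.

Under the additional hypothesis, $Q(B_-) = Q(p^*B, B_-) = Q(B, p_*B_-) \geq 0$. Therefore $Q(B_-) = 0$ and $\vol(B) = Q(B)^2 = B^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Take $D$ as in Lemma~\ref{lem:class}, and let $V'$ be the model constructed in the proof of Lemma~\ref{lem:volume} for $B = D$. The pushforward $D'$ is a nef and big integral Weil divisor with $D'^4 = 32\,m(d)^2$. By a theorem of Birkar \cite[Theorem 1.1]{Birkar23}, there is a universal integer $\ell$ such that $\ell$ times any nef and big integral divisor, on any projective fourfold with canonical singularities and trivial canonical class, defines a birational map. So $V$ is birational to a projective variety of degree at most $32\,\ell^4 m(d)^2$. Taking a general linear projection, we obtain
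\[ \irr(X) \leq 2 \irr(V) \leq 64\, \ell^4\, m(d)^2. \]
The remaining assertions follow from Lemma~\ref{lem:pell} below.
\end{proof}

The last part of this lemma is a classical argument going back to Legendre.

\begin{lem}\label{lem:pell}
One has $m(d) \leq 2\sqrt{3d}$ for all $d \geq 1$. If $d = 3k^2+1$, or if $d$ is a prime congruent to $7$ modulo $12$, then $m(d) \leq 3$.
\end{lem}

\begin{proof}
For the first claim, take $a = 1$ and let $b$ be the largest integer less than $\sqrt{3d}$. For the second, it suffices to solve $da^2 - 3c^2 = 1$ and put $b = 3c$. If $d = 3k^2+1$, take $(a,c) = (1,k)$.

Let $d \equiv 7 \pmod{12}$ be prime, and let $(x,y)$ be the least positive solution of $x^2 - 3dy^2 = 1$. Since $3d \equiv 1 \pmod 4$, $x$ is odd and $y$ is even. The coprime integers $(x+1)/2$ and $(x-1)/2$ have product $3d(y/2)^2$. They can thus be written as $ua^2$ and $vc^2$ with $uv = 3d$, and then $ua^2 - vc^2 = 1$. The case $u = 1$ contradicts the minimality of $(x,y)$. If $3$ divides $u$, then $v \equiv 1 \pmod 3$ and $-c^2 \equiv 1 \pmod 3$, which is impossible. Hence $(u,v) = (d,3)$.
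\end{proof}

\begin{thebibliography}{99}

\bibitem{AP92} A. Alzati and G. P. Pirola, \textit{On the holomorphic length of a complex projective variety}, Arch. Math. \textbf{59} (1992), 398--402.

\bibitem{BakkerLehn22} B. Bakker and C. Lehn, \textit{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022), 223--265.

\bibitem{BDELU17} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery, \textit{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem{Birkar23} C. Birkar, \textit{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.

\bibitem{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BL04} C. Birkenhake and H. Lange, \textit{Complex Abelian Varieties}, 2nd ed., Springer, 2004.

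\bibitem{Chen19} N. Chen, \textit{Degree of irrationality of very general abelian surfaces}, Algebra Number Theory \textbf{13} (2019), 2191--2198.

\bibitem{CM26} N. Chen and O. Martin, \textit{A primer on measures of irrationality}, La Matematica \textbf{5} (2026), article 21.

\bibitem{Floccari24} S. Floccari, \textit{Sixfolds of generalized Kummer type and K3 surfaces}, Compos. Math. \textbf{160} (2024), 388--410.

\bibitem{FF26} S. Floccari and L. Fu, \textit{The hyper-Kummer construction}, arXiv:2607.07528.

\bibitem{GRS26} F. Giovenzana, A. Rojas and J. Song, \textit{A locally complete family of Kummer type hyperk\"ahler fourfolds}, arXiv:2611.16593.

\bibitem{HT13} B. Hassett and Y. Tschinkel, \textit{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. \textbf{13} (2013), 33--56.

\bibitem{Huybrechts99} D. Huybrechts, \textit{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113.

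\bibitem{Huybrechts03} D. Huybrechts, \textit{The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. \textbf{326} (2003), 499--513.

\bibitem{KM18} S. Kapfer and G. Menet, \textit{Integral cohomology of the generalized Kummer fourfold}, Algebr. Geom. \textbf{5} (2018), 523--567.

\bibitem{LMP24} C. Lehn, G. Mongardi and G. Pacienza, \textit{The Morrison--Kawamata cone conjecture for singular symplectic varieties}, Selecta Math. \textbf{30} (2024); arXiv:2207.14754.

\bibitem{Markman13} E. Markman, \textit{Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections}, Kyoto J. Math. \textbf{53} (2013), 345--403.

\bibitem{Markman14} E. Markman, \textit{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, in: Algebraic and Complex Geometry, Springer, 2014; arXiv:1301.6584.

\bibitem{Martin22} O. Martin, \textit{The degree of irrationality of most abelian surfaces is 4}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 569--574.

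\bibitem{Matsushita00} D. Matsushita, \textit{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. \textbf{7} (2000), 389--391.

\bibitem{Matsushita17} D. Matsushita, \textit{On isotropic divisors on irreducible symplectic manifolds}, Adv. Stud. Pure Math. \textbf{74} (2017), 291--312.

\bibitem{Schwald20} M. Schwald, \textit{Fujiki relations and fibrations of irreducible symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020).

\bibitem{Voisin22} C. Voisin, \textit{On fibrations and measures of irrationality of hyper-K\"ahler manifolds}, Rev. Un. Mat. Argentina \textbf{64} (2022); arXiv:2201.07037.

\end{thebibliography}

\end{document}
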